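\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\ca}[1]{\mathcal{#1}}
\newcommand{\GK}{\operatorname{GKdim}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\trop}{\operatorname{trop}}
\newcommand{\bs}{\mathbf{s}}
\renewcommand{\phi}{\varphi}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{setup}[definition]{Setup}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\title{Noetherian domains whose Gelfand--Kirillov dimension has arbitrary denominator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
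\maketitle

\begin{abstract}
Every real number $r\ge2$ is the Gelfand--Kirillov dimension of a finitely generated algebra. We study the corresponding realisation problem for noetherian domains. Over any field, and for any integer $c\ge4$, we realise every element of $\frac1c\bb Z$ which is at least $6c^3$. Thus every rational number occurs modulo $\bb Z$, and the gaps in the set of dimensions shrink to zero at infinity. The same holds for connected graded domains. Our algebras are crossed products of a nilpotent group with a ring of functions on a degenerating abelian scheme; the denominator is the nilpotency class of the group.
\end{abstract}

\tableofcontents

\section{Introduction}

The Gelfand--Kirillov dimension $\GK B$ of a finitely generated algebra $B$ over a field is the exponent of its growth. Its finite values are exactly $0$, $1$ and the real numbers $r\ge2$, by work of Borho and Kraft \cite{BK} and of Bergman; see \cite[chapters 1 and 2]{KL}.

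The algebras used to realise these values have many zero-divisors and are not noetherian. It is a long-standing problem to decide which values remain for domains, or for noetherian algebras, and in particular whether they are all integers. Stafford and Van den Bergh \cite{SV} remark on the absence of domains of non-integer dimension, and we have found neither such a domain nor such a noetherian algebra in the literature. Several theorems exclude fractional values. Noetherian PI algebras have integer dimension when it is finite \cite{LS}, as do twisted homogeneous coordinate rings of $\sigma$-ample line bundles \cite{Keeler} and birationally commutative surfaces \cite{Rogalski}. Smoktunowicz \cite{Smoktunowicz}, proving a conjecture of Artin and Stafford \cite{AS}, showed that no connected graded domain has dimension strictly between $2$ and $3$.

We show that in large dimension there is no restriction at all on the denominator, and that there are no gaps of any fixed width.

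\subsection{Statements of main results}

We first fix what we mean by growth.

\begin{definition}
Let $B$ be a finitely generated algebra over a field $k$, and let $V\subseteq B$ be a finite-dimensional generating subspace containing $1$. Then
\[
\GK B=\limsup_{n\to\infty}\frac{\log\dim_kV^n}{\log n}.
\]
We say that $B$ has \emph{growth $n^r$} if $n^{-r}\dim_kV^n$ is bounded above and below by positive constants. This implies $\GK B=r$. Neither notion depends on $V$.
\end{definition}

Throughout, `noetherian' means left and right noetherian.

\begin{theor\protect\relax em}
\end{theor\protect\relax em}
```

The listing above broke off at a malformed environment; the complete paper follows.

```latex
\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\ca}[1]{\mathcal{#1}}
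\newcommand{\GK}{\operatorname{GKdim}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\trop}{\operatorname{trop}}
\newcommand{\bs}{\mathbf{s}}
\renewcommand{\phi}{\varphi}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{setup}[definition]{Setup}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\title{Noetherian domains whose Gelfand--Kirillov dimension has arbitrary denominator}
\author{}

\begin{document}
\maketitle

\begin{abstract}
Every real number $r\ge2$ is the Gelfand--Kirillov dimension of a finitely generated algebra. We study the corresponding realisation problem for noetherian domains. Over any field, and for any integer $c\ge4$, we realise every element of $\frac1c\bb Z$ which is at least $6c^3$. Thus every rational number occurs modulo $\bb Z$, and the gaps in the set of dimensions shrink to zero at infinity. The same holds for connected graded domains. Our algebras are crossed products of a nilpotent group with a ring of functions on a degenerating abelian scheme; the denominator is the nilpotency class of the group.
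\end{abstract}

\tableofcontents

\section{Introduction}

The Gelfand--Kirillov dimension $\GK B$ of a finitely generated algebra $B$ over a field is the exponent of its growth. Its finite values are exactly $0$, $1$ and the real numbers $r\ge2$, by work of Borho and Kraft \cite{BK} and of Bergman; see \cite[chapters 1 and 2]{KL}.

The algebras used to realise these values have many zero-divisors and are not noetherian. It is a long-standing problem to decide which values remain for domains, or for noetherian algebras, and in particular whether they are all integers. Stafford and Van den Bergh \cite{SV} remark on the absence of domains of non-integer dimension, and we have found neither such a domain nor such a noetherian algebra in the literature. Several theorems exclude fractional values. Noetherian PI algebras have integer dimension when it is finite \cite{LS}, as do twisted homogeneous coordinate rings of $\sigma$-ample line bundles \cite{Keeler} and birationally commutative surfaces \cite{Rogalski}. Smoktunowicz \cite{Smoktunowicz}, proving a conjecture of Artin and Stafford \cite{AS}, showed that no connected graded domain has dimension strictly between $2$ and $3$.

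We show that in large dimension there is no restriction on the denominator, and that there are no gaps of any fixed width.

\subsection{Statements of main results}

We first fix what we mean by growth.

\begin{definition}
Let $B$ be a finitely generated algebra over a field $k$, and let $V\subseteq B$ be a finite-dimensional generating subspace containing $1$. Then
\[
\GK B=\limsup_{n\to\infty}\frac{\log\dim_kV^n}{\log n}.
\]
We say that $B$ has \emph{growth $n^r$} if $n^{-r}\dim_kV^n$ is bounded above and below by positive constants. This implies $\GK B=r$. Neither notion depends on $V$.
\end{definition}

Throughout, `noetherian' means left and right noetherian. We prove:

\begin{theorem}[corollary \ref{cor:main}]\label{thm:intro}
Let $k$ be a field and $c\ge4$ an integer. Let $r\in\frac1c\bb Z$ with $r\ge6c^3$. Then there exist
\begin{enumerate}
\item a finitely generated noetherian domain over $k$ of growth $n^r$;
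\item a connected graded domain over $k$, finitely generated in degree one, of growth $n^r$.
\end{enumerate}
\end{theorem}

In both classes, therefore, the dimension takes every value in $\bb Q/\bb Z$, and every large real number $x$ lies within $O(x^{-1/3})$ of a dimension. The building block (theorem \ref{thm:growth}) is a noetherian domain $B_c$ of dimension
\[
d_c=\frac{(c+2)(5c+11)}{2}-\frac1c.
\]

The theorem does not describe the whole set of dimensions. We do not know whether irrational values occur, or how small a non-integer value can be. The graded domains in (2) are not claimed to be noetherian.

\subsection{Comparison to twisted homogeneous coordinate rings}

The algebras closest to ours are the twisted homogeneous coordinate rings of Artin and Van den Bergh \cite{AV}. These are built from an automorphism of a projective variety. Riemann--Roch expresses their Hilbert function through the action on the N\'eron--Severi group, and this is why their dimension is an integer \cite{Keeler}. We too start from automorphisms of a projective variety, namely a power $A$ of an elliptic curve. Two things are different:
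\begin{enumerate}
\item The variety $A$ is defined over $k(t)$ and degenerates at $t=0$, while dimensions are counted over $k$. Riemann--Roch only gives the dimension over $k(t)$, which must then be multiplied by a height. This height is essentially an integral over the real torus attached to the degeneration.
\item In place of a single automorphism we use a nilpotent group of class $c$, and we twist by a $2$-cocycle. A loop in the group then determines a rational function on $A$.
\end{enumerate}

The exponent arises as follows. A loop of length $w$ gives a sum of about $w^c$ values of a periodic function along an orbit of a rotation of the circle. Such a sum usually cancels, but moving the loop through a distance $n$ offers $n$ different rotations. Typically one of them is by an angle of about $1/n$, and for this one there is no cancellation until $w^c\approx n$. A word of length $n$ can run around this loop $n/w$ times, which produces the height $n^{2-1/c}$.

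Several ingredients come from elsewhere. Irving \cite{Irving} obtained finitely generated noetherian rings by inverting an orbit of elements. The use of Fujita's vanishing theorem for twisted products of linear systems follows Keeler \cite{Keeler}. Our height is of the type introduced by Moriwaki \cite{Moriwaki}, and its computation is an elementary case of Gubler's tropical equidistribution \cite{Gubler}. Bridson \cite{Bridson} used the distortion of the centre of a nilpotent group to obtain fractional exponents for Dehn functions.

\subsection{Outline of the paper}

In section \ref{sec:definition} we construct $B_c$, show that it is a noetherian domain, and reduce its growth to that of a sequence of spaces $W_n$ of functions on $A$. In section \ref{sec:heights} we define the height of such a space, and use it to compare dimensions over $k$ and over $k(t)$. The height is estimated in section \ref{sec:loops}, and the dimension over $k(t)$ in section \ref{sec:rank}. These estimates are combined in section \ref{sec:growth}. Section \ref{sec:example} spells out the case $c=4$.

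We write $f\ll g$ if $f\le Cg$ for a positive constant $C$, and $f\asymp g$ if $f\ll g\ll f$. Constants, including those denoted $C$, may depend on the algebra and its generators, but not on $n$. We put $\bb T=\bb R/\bb Z$, and write $\|\theta\|$ for the distance from $\theta\in\bb T$ to $0$.

\section{Definition and basic properties of the algebras}\label{sec:definition}

\begin{setup}\label{setup}
Fix a field $k$ and an integer $c\ge4$, and put $g=c+3$.
\begin{enumerate}
\item Let $K=k(t)$, $\delta=t(1-27t)$ and $S=k[t,\delta^{-1}]$. The equation
\[
y^2+xy+ty=x^3
\]
has discriminant $t^3(1-27t)$, so defines an elliptic curve $\ca E/S$, with generic fibre $E$. The section $P=(0,0)$ has order $3$. The open subscheme $\ca E^\circ=\ca E\setminus\{0,\pm P\}$ is affine, with coordinate ring generated over $S$ by $x^{\pm1}$ and $y$.
\item Let $\bar y=-y-x-t$, so that $y\bar y=-x^3$, and put $\phi=y/\bar y$. This is a unit on $\ca E^\circ$, with divisor $3(P)-3(-P)$, and $\phi(-Q)=\phi(Q)^{-1}$.
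\item Let $\ca P\subseteq\bb Z[X]$ be the group of polynomials of degree less than $c$. Let $G=\ca P\rtimes\bb Z$ be the group of permutations of $\bb Z^2$ generated by
\[
\sigma(a,l)=(a+1,l),\qquad\tau_p(a,l)=(a,l+p(a))\quad(p\in\ca P).
\]
We have $\sigma\tau_p\sigma^{-1}=\tau_{p(X-1)}$, and $\tau_1$ is central. We write $G_n$ for the set of products of at most $n$ of the generators $\sigma^{\pm1}$ and $\tau_{X^j}^{\pm1}$, $0\le j<c$. We put $o=(0,0)$, and call $a$ the \emph{column} of $(a,l)$.
\item For $s=(a,l)\in\bb Z^2$ put
\[
[s]=(1,a,\dots,a^c,l,al)\in\bb Z^g,
\]
and let $M$ be the lattice, of rank $g$, generated by these vectors. The span of the functions $1,a,\dots,a^c,l,al$ is stable under $G$, so $G$ acts on $M$ by $\gamma[s]=[\gamma s]$.
\item Let $\ca A=\Hom(M,\ca E)\cong\ca E^g$, with generic fibre $A$. Let $\pi_s\colon\ca A\to\ca E$ be evaluation at the primitive vector $[s]$. For a function $f$ on $E$ we write $f_s=f\circ\pi_s$. Then $G$ acts on the function field $K(A)$, and $\gamma(f_s)=f_{\gamma s}$.
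\end{enumerate}
\end{setup}

\begin{lemma}\label{lem:group}\leavevmode
\begin{enumerate}
\item For a fixed finite set $F\subseteq\bb Z^2$, every $(a,l)\in G_nF$ has $|a|\ll n$ and $|l|\ll n^c$.
\item Every $(a,l)$ with $0\le a\le n$ and $0\le l\le n^c$ lies in $G_{Cn}o$.
\item We have $\#G_n\asymp n^{1+c(c+1)/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
A generator changes $a$ by at most $1$ and $l$ by at most $\max(1,|a|)^{c-1}$, which gives (1).

The identity $\sum_i(-1)^i\binom ji(X-in)^j=j!\,n^j$ shows that, for $0\le j<c$ and $d\in\bb Z$, vertical translation by $d\,j!\,n^j$ has length $O(n+|d|)$. Every $0\le l\le n^c$ can be written as $\sum_{j<c}d_j\,j!\,n^j$ with $0\le d_j\le cn$. This gives (2).

By \cite{Bass}, balls in a finitely generated nilpotent group have size $\asymp n^{\sum ir_i}$, where $r_i$ is the rank of the $i$-th lower central quotient. Here $r_1=2$ and $r_2=\dots=r_c=1$, and the later quotients vanish.
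\end{proof}

Fix a finite set $F_0\subseteq\bb Z^2$ containing $o$ such that the $[s]$, $s\in F_0$, generate $M$. For finite $F\supseteq F_0$ let $U_F=\bigcap_{s\in F}\pi_s^{-1}\ca E^\circ$ and $R_F=\ca O(U_F)$. We define
\[
R=\bigcup_FR_F\subseteq K(A).
\]

\begin{lemma}\label{lem:R}
The ring $R$ is generated over $S$ by the $x_s^{\pm1}$ and $y_s$, and is stable under $G$. Each tensor power $R^{\otimes j}$ over $k$ is a noetherian domain.
\end{lemma}
\begin{proof}
The surjection $\bb Z^F\to M$ splits, so $(\pi_s)_{s\in F}$ embeds $U_F$ as a closed subscheme of $(\ca E^\circ)^F$. Thus $U_F$ is affine, and the first assertion follows.

Let $I$ be an ideal of $R$. Since $U_F\to U_{F_0}$ is an open immersion of affine schemes, every ideal of $R_F$ is generated by its intersection with $R_{F_0}$. Applying this to $I\cap R_F$ for all $F$, we see that $I$ is generated by the finitely generated ideal $I\cap R_{F_0}$. The schemes $U_F$ are geometrically integral over $k$, so the same argument applies to their powers.
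\end{proof}

Next we twist the action of $G$. Define $\Phi_s\in R^\times$ for all $s\in\bb Z^2$ by
\[
\Phi_{(a,0)}=1,\qquad\Phi_{(a,l+1)}=\Phi_{(a,l)}\,\phi_{(a,l)}.
\]
Let $\tilde R=R[z_a^{\pm1}:a\in\bb Z]$, and put $z_{(a,l)}=z_a\Phi_{(a,l)}$. As a commutative $R$-algebra, $\tilde R$ is generated by the units $z_s$ subject only to the relations $z_{\tau_1s}=z_s\phi_s$. Since $\tau_1$ is central, the rule $\gamma(z_s)=z_{\gamma s}$ extends the action of $G$ to $\tilde R$.

\begin{definition}
In the skew group ring $\tilde R\rtimes G$ put $T=z_o\sigma$. We define $B=B_c$ to be the subalgebra generated by $R$, the elements $\tau_p$ for $p\in\ca P$, and $T^{\pm1}$.
\end{definition}

\begin{proposition}\label{prop:noetherian}
We have $B=\bigoplus_{p\in\ca P,\,i\in\bb Z}R\,\tau_pT^i$. Each tensor power $B^{\otimes j}$ is a finitely generated noetherian domain over $k$.
\end{proposition}
\begin{proof}
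Conjugation by $T$ acts on $R$ as $\sigma$, and with $p'=p(X-1)$ we have
\[
T\tau_pT^{-1}=z_o\,\tau_{p'}z_o^{-1}=\Phi_{(0,p'(0))}^{-1}\,\tau_{p'}.
\]
So it restricts to an automorphism of $R\rtimes\ca P$. Hence $B$ is obtained from $R$ by $c+1$ successive skew Laurent extensions, and has the stated decomposition. In the same way $B^{\otimes j}$ is an iterated skew Laurent extension of $R^{\otimes j}$. Such extensions preserve the class of noetherian domains \cite[section 1.4]{MR}. As $G$ is transitive on $\bb Z^2$, the algebra $B$ is generated by $t$, $\delta^{-1}$, $x_o^{\pm1}$, $y_o$, $T^{\pm1}$ and the $\tau_{X^j}^{\pm1}$.
\end{proof}

In particular $B$ is graded by $G$, with identity component $R$.

\begin{definition}\label{def:words}
A \emph{letter} is one of $1$, $T^{\pm1}$, $\tau_{X^j}^{\pm1}$ $(0\le j<c)$. A \emph{word of length $n$} is a product $e_1\cdots e_n$ of letters. Its \emph{path} is the sequence $(\gamma_0,\dots,\gamma_n)$, where $\gamma_i\in G$ is the degree of $e_1\cdots e_i$. The word is a \emph{loop} if $\gamma_n=1$, in which case it is a unit of $R$.

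Fix a finite-dimensional subspace $V_0\subseteq R$ containing $1,t,\delta^{-1},x_o^{\pm1},y_o$. Let $V$ be spanned by $V_0$ and the letters. We put
\[
W_n=V^n\cap R,\qquad W_n'=\sum\gamma_0(V_0)\gamma_1(V_0)\cdots\gamma_n(V_0),
\]
the sum being over the paths of all words of length $n$.
\end{definition}

\begin{lemma}\label{lem:reduction}\leavevmode
\begin{enumerate}
\item We have $\dim V^n\le\#G_n\cdot\dim W_{2n}$ and $\#G_n\cdot\dim W_n\le\dim V^{2n}$.
\item We have $W_n'\subseteq W_{3n+1}$ and $W_n\subseteq\sum_uuW_n'$, where $u$ runs over the loops of length $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
The space $V^n$ is graded, with degrees in $G_n$. For $\gamma\in G_n$ choose a word of length $n$ and degree $\gamma$. Multiplication by this word embeds $W_n$ in the $\gamma$-component of $V^{2n}$, and multiplication by its inverse embeds the $\gamma$-component of $V^n$ in $W_{2n}$. This proves (1). Both parts of (2) follow from the identity
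\[
f_0e_1f_1\cdots e_nf_n=\gamma_0(f_0)\cdots\gamma_n(f_n)\cdot e_1\cdots e_n\qquad(f_i\in V_0).\qedhere
\]
\end{proof}

\section{Heights of spaces of functions}\label{sec:heights}

The construction of $B$ commutes with extension of $k$, and growth is not changed by such an extension. Until the end of the proof of theorem \ref{thm:growth} we therefore assume that \emph{$k$ is algebraically closed and uncountable}.

For each $v\in\bb P^1(k)$ fix an extension $|\cdot|_v$ to $\bar K$ of the absolute value $e^{-\operatorname{ord}_v}$ on $K$. The place $t=0$ is denoted by $0$. In this section $m$ is always a prime, at least $5$ and different from the characteristic.

\begin{lemma}\label{lem:local}
There exist real numbers $C_v\ge0$, almost all zero, a homomorphism $\trop\colon E(\bar K)\to\bb T$, and a continuous piecewise affine function $b\colon\bb T\to\bb R$, with the following properties.
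\begin{enumerate}
\item The function $b$ is odd and not identically zero, and $\trop(E[m])=\bb T[m]$ for all $m$.
\item For every $m$ and every $Q\in E[m]\setminus\{0\}$, the numbers $|x(Q)|_v^{\pm1}$ and $|y(Q)|_v$ are at most $e^{C_v}$.
\item For the same $Q$, we have $|\phi(Q)|_v=1$ if $v\ne0$, and $\log|\phi(Q)|_0=b(\trop Q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $v$, and choose $\varpi\in\bar K$ with $|\varpi|_v=\rho:=\max(1,|t|_v^{1/3})$. In the coordinates $x/\varpi^2$, $y/\varpi^3$ the Weierstrass equation is $v$-integral. The $m$-division polynomial has leading coefficient $m$, a unit, so $|x|_v\le\rho^2$ at the non-zero points of $E[m]$. Also $x\circ[3]$ is the quotient of a monic integral polynomial of degree $9$ by an integral polynomial of smaller degree (see \cite[exercise 3.7]{Silverman} for both facts). Since $3(Q\pm P)=3Q$, we get $|x(Q\pm P)|_v\le\rho^2$ as well.

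The addition law gives $x(Q+P)=-ty/x^2$ and $x(Q-P)=-t\bar y/x^2$, evaluated at $Q$. Hence
\[
x(Q)\,x(Q+P)\,x(Q-P)=-t^2,\qquad\phi(Q)=x(Q+P)/x(Q-P).
\]
It follows that $|t|_v^2\rho^{-4}\le|x(Q)|_v\le\rho^2$, and the equation gives $|y(Q)|_v\le\rho^3$. This proves (2). If $v\ne0$ then $|t|_v^2=\rho^6$, so all three factors have absolute value $\rho^2$, and $|\phi(Q)|_v=1$.

At $v=0$ the equation is minimal, with split multiplicative reduction, and $P$ reduces to the node. We use the Tate uniformisation $\bb G_m/q^{\bb Z}$ of $E$ \cite{Tate}. Under it, the points of non-singular reduction are the classes of units, and the function
\[
\vartheta(\zeta)=\prod_{i\ge0}(1-q^i\zeta)\prod_{i>0}(1-q^i/\zeta)
\]
has simple zeros exactly at $q^{\bb Z}$. Define $\trop$ by $\zeta\mapsto\log|\zeta|_0/\log|q|_0$; it maps $E[m]$ onto $\bb T[m]$. If $\zeta_0$ lifts $P$, then comparing divisors gives
\[
\phi=\lambda\zeta^j\,\vartheta(\zeta/\zeta_0)^3\,\vartheta(\zeta\zeta_0)^{-3}
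\]
for some constant $\lambda$ and integer $j$.

Let $\zeta$ lift $Q$, and let $\eta$ be one of the elements $q^i(\zeta\zeta_0^{\pm1})^{\pm1}$. Its class in $E$ is torsion and non-zero. So if $|\eta|_0=1$ then $\eta$ is a root of unity other than $1$, and lies in $k$. In every case $|1-\eta|_0=\max(1,|\eta|_0)$. Substituting this into the product, we obtain a continuous piecewise affine function $b$ on $\bb R$, independent of $Q$ and $m$, with $\log|\phi(Q)|_0=b(\log|\zeta|_0/\log|q|_0)$. It is periodic and odd on a dense set of arguments, hence everywhere. Finally $\trop P$ has order $3$, since $P$ reduces to the node. The corners contributed by the two theta functions therefore lie at the distinct points $\pm\trop P$, and $b\ne0$.
\end{proof}

For finite $F\supseteq F_0$ let $A[m]_F$ be the set of $Q\in A[m](\bar K)$ with $\pi_sQ\ne0$ for all $s\in F$. It is a Galois-stable subset of $U_F(\bar K)$. By induction on $g$, a proper closed subset of $E^g$ contains $O(m^{2g-2})$ of the $m^{2g}$ points of $E[m]^g$. In particular $A[m]_F$ has density tending to $1$ in $A[m]$.

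\begin{definition}
Let $W\subseteq R_F$ be a finite-dimensional $k$-subspace containing $1$, spanned by $f_0,\dots,f_j$. For $Q\in A[m]_F$ let $h_Q(W)\ge0$ be the Weil height over $K$ of the point $(f_0(Q):\dots:f_j(Q))$. The \emph{height} of $W$ is
\[
h(W)=\limsup_{m\to\infty}\frac1{\#A[m]_F}\sum_{Q\in A[m]_F}h_Q(W).
\]
For $\psi\in R$ we put $h(\psi)=h(k+k\psi)$. Then $h(\psi^j)=j\,h(\psi)$ for $j\ge1$.
\end{definition}

By lemma \ref{lem:local}(2), which applies to all conjugates of $Q$, the numbers $h_Q(W)$ are bounded independently of $Q$ and $m$. So $h(W)$ is finite and does not depend on $F$. Since $A[m]_F$ is Galois-stable, we have
\begin{equation}\label{eq:places}
\sum_{Q\in A[m]_F}h_Q(W)=\sum_{Q\in A[m]_F}\sum_v\log\max_i|f_i(Q)|_v.
\end{equation}
The height controls dimensions from both sides.

\begin{lemma}\label{lem:dimension}
Let $W\subseteq R$ be a finite-dimensional subspace containing $1$, and let $KW$ be its $K$-span in $K(A)$.
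\begin{enumerate}
\item We have $\dim_kW\le(2h(W)+2)\dim_KKW$.
\item If $\psi\in R$ and $h(\psi)>h(W)$, then the sum $\sum_{i\ge0}\psi^iW$ is direct.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For large $m$, at least half of the points of $A[m]_F$ satisfy $h_Q(W)\le2h(W)+1$. As $m$ varies these points are thus Zariski dense. Put $N=\dim_KKW$. We can choose $N$ such points $Q_1,\dots,Q_N$ so that evaluation at them is an isomorphism $KW\otimes_K\bar K\to\bar K^N$.

Let $\ca V$ be the subsheaf of the constant sheaf $KW$ on $\bb P^1_k$ generated by $W$. It is a globally generated vector bundle of rank $N$, so
\[
\dim_kW\le h^0(\ca V)=\deg\ca V+N.
\]
The line bundle $\det\ca V$ is generated by the wedge products $f_I$ of $N$ of the $f_i$. Its degree is therefore the height of the point $(f_I)_I$ of projective space, where we identify $\bigwedge^NKW$ with $K$. This is the same point as $(\det(f_i(Q_j))_{i\in I,\,j})_I$. By the ultrametric inequality its height is at most $\sum_jh_{Q_j}(W)\le N(2h(W)+1)$.

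(2) Suppose that $\sum_{i=0}^jw_i\psi^i=0$ with $w_i\in W$ and $w_j\ne0$. At any $Q$, and for any absolute value,
\[
|w_j(Q)|\max(1,|\psi(Q)|)\le\max_i|w_i(Q)|.
\]
If $w_j(Q)\ne0$, the product formula yields $h_Q(k+k\psi)\le h_Q(W)$. The remaining $Q$ have density tending to zero, and their heights are bounded. So $h(\psi)\le h(W)$.
\end{proof}

Let $\bb T_M=\Hom(M,\bb T)$; integrals over it are taken for the Haar probability measure. A \emph{monomial} is a finite product $u=\prod_s\phi_s^{n_s}$ with $n_s\in\bb Z$. Its \emph{tropicalisation} is the continuous function
\[
u^\flat(\xi)=\sum_sn_s\,b(\xi[s])\qquad(\xi\in\bb T_M).
\]
Every loop is a monomial; an explicit formula is given in lemma \ref{lem:loop}.

\begin{lemma}\label{lem:integral}\leavevmode
\begin{enumerate}
\item We have $h(W_n')\ll n$.
\item We have $h(W_n)\ll n+\int\max_u|u^\flat|$, the maximum being over the loops of length $n$.
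\item Any monomials $u_1,\dots,u_j$ have a $k$-linear combination $\psi$ with
\[
h(\psi)\ge\int\max(0,u_1^\flat,\dots,u_j^\flat).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Write the elements of a basis of $V_0$ as polynomials over $S$ in the $x_s^{\pm1}$ and $y_s$. Applying $\gamma\in G$ only changes the indices $s$. So by lemma \ref{lem:local}(2) there are $C_v'\ge0$, almost all zero, with $\log|\gamma(f)(Q)|_v\le C_v'$ for all $f\in V_0$ and $\gamma\in G$, whenever $Q\in A[m]_F$ and $F$ contains the indices involved. Now (1) follows from \eqref{eq:places}.

For a monomial $u$, lemma \ref{lem:local}(3) gives $|u(Q)|_v=1$ for $v\ne0$, and $\log|u(Q)|_0=u^\flat(\trop\circ Q)$. The map $Q\mapsto\trop\circ Q$ is a surjective homomorphism $A[m]\to\bb T_M[m]$. Hence the average over $A[m]_F$ of a continuous function of $\trop\circ Q$ tends to its integral. Together with lemma \ref{lem:reduction}(2), this proves (2).

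For (3), let $k_0\subseteq k$ be the algebraic closure of the prime field. Take $\psi=\sum\lambda_iu_i$ with the $\lambda_i\in k$ linearly independent over $k_0$. The values $u_i(Q)$ lie in the algebraic closure of $k_0(t)$, whose residue field for $|\cdot|_0$ is $k_0$. So there is no cancellation, and $|\psi(Q)|_0=\max_i|u_i(Q)|_0$. The other places contribute non-negative terms to \eqref{eq:places}.
\end{proof}

\section{Tropicalisations of loops}\label{sec:loops}

We now estimate the integrals in lemma \ref{lem:integral}. For $\xi\in\bb T_M$ we can write
\[
\xi[(a,l)]=\alpha_a+l\theta_a,\qquad\theta_a=\theta_0+a\omega,
\]
where $\alpha_a$, $\theta_a$ and $\omega$ are the values of $\xi$ on non-zero elements of $M$. Values on linearly independent elements of $M$ are independent and uniformly distributed. This applies to $\alpha_a,\alpha_{a'},\theta_a,\theta_{a'}$ whenever $a\ne a'$.

Since $b$ is odd, continuous and piecewise affine, its Fourier coefficients satisfy $\hat b(0)=0$ and $|\hat b(r)|\ll r^{-2}$. Summing geometric series, we find for any interval $I\subseteq\bb Z$ that
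\begin{equation}\label{eq:rotation}
\Bigl|\sum_{l\in I}b(\alpha+l\theta)\Bigr|\ll\sum_{r\ge1}r^{-2}\min\bigl(\#I,\|r\theta\|^{-1}\bigr).
\end{equation}

\begin{lemma}\label{lem:loop}
Let $u=e_1\cdots e_n$ be a loop with path $(\gamma_i)$, and write $s_i=\gamma_io=(a_i,l_i)$. Then
\begin{equation}\label{eq:loop}
u=\prod_{e_i=T}\Phi_{s_{i-1}}\prod_{e_i=T^{-1}}\Phi_{s_i}^{-1}.
\end{equation}
Moreover $u$ is a product of factors $(\Phi_{s_i}/\Phi_{s_j})^{\pm1}$, indexed by a set $\ca J(u)$ of pairs $0\le i<j\le n$ such that
\begin{enumerate}
\item $a_i=a_j$ and $|l_i-l_j|\ll(j-i)^c$;
\item the intervals $[i,j)$ belonging to pairs with the same column $a_i$ are disjoint.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $T=z_o\sigma$ and $T^{-1}=z_{\sigma^{-1}o}^{-1}\sigma^{-1}$. Moving all group elements to the right gives \eqref{eq:loop} with $z$ in place of $\Phi$. The factors in column $a$ come from the steps at which the sequence $(a_i)$ passes between $a$ and $a+1$. These steps alternate in direction and are even in number. So the variables $z_a$ cancel, proving \eqref{eq:loop}.

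In each column, pair the first factor with the second, the third with the fourth, and so on, and discard pairs with $i=j$. Then (2) holds. For a pair $(i,j)$, lemma \ref{lem:group}(1) gives $\gamma_i^{-1}\gamma_jo=(0,l)$ with $|l|\ll(j-i)^c$. Since $\gamma_i$ commutes with $\tau_1$, we have $l_j-l_i=l$.
\end{proof}

\begin{proposition}\label{prop:upper}
We have $\int\max_u|u^\flat|\ll n^{2-1/c}$, the maximum being over the loops of length $n$.
\end{proposition}
\begin{proof}
Put
\[
\Theta(\xi)=\max_u\sum_{(i,j)\in\ca J(u)}\min\bigl((j-i)^c,\|\theta_{a_i}\|^{-1}\bigr).
\]
Lemma \ref{lem:loop} and \eqref{eq:rotation} give $|u^\flat(\xi)|\ll\sum_rr^{-2}\Theta(r\xi)$. Multiplication by $r$ preserves the Haar measure, so it suffices to bound $\int\Theta$.

Let $w$ run over $1,2,4,\dots$, and call a column $a$ \emph{$w$-resonant} if $|a|\le n$ and $\|\theta_a\|\le w^{-c}$. For a given loop $u$, let $N_w$ be the number of pairs in $\ca J(u)$ with $j-i\ge w$ whose column is $w$-resonant. Then the sum in the definition of $\Theta$ is at most $2^c\sum_ww^cN_w$.

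Let $m_w(\xi)$ be the largest number of $w$-resonant columns among $2w$ consecutive integers. To a pair $(i,j)$ counted by $N_w$ we assign the $w$ times $i\le i'<i+w$. At these times $|a_{i'}-a_i|<w$. By lemma \ref{lem:loop}(2), a given time is assigned to at most one pair in each column, hence to at most $m_w$ pairs in all. Therefore $wN_w\le n\,m_w$, and
\begin{equation}\label{eq:theta}
\Theta\le2^cn\sum_ww^{c-1}m_w.
\end{equation}

We bound $\int m_w$ in two ways. First, each column is $w$-resonant with probability at most $2w^{-c}$, so $\int m_w\ll nw^{-c}$. Second, if $a$ and $a+d$ are both $w$-resonant then $\|d\omega\|\le2w^{-c}$. Hence
\[
m_w\le1+\#\{0<d<2w:\|d\omega\|\le2w^{-c}\},
\]
and $\int m_w\le1+8w^{1-c}\le9$. Substituting into \eqref{eq:theta},
\[
\int\Theta\ll n\sum_{w\le n^{1/c}}w^{c-1}+n\sum_{w>n^{1/c}}\frac nw\ll n^{2-1/c}.\qedhere
\]
\end{proof}

The next proposition will show that this estimate is sharp.

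\begin{proposition}\label{prop:lower}
Let $w$ be a sufficiently large integer and $n=w^c$. There are monomials $u_1,\dots,u_n$ such that
\begin{enumerate}
\item every product of at most $w^{c-1}$ of them, with repetitions allowed, is a loop of length $O(n)$;
\item $\int\max(0,u_1^\flat,\dots,u_n^\flat)\gg n$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $0\le i\le c$ let $p_i=(-1)^i\binom ci\,wX^{c-1}$, and consider the word
\begin{equation}\label{eq:spline}
u=\tau_{p_0}T^w\tau_{p_1}T^w\cdots T^w\tau_{p_c}T^{-cw}.
\end{equation}
It has length $O(w)$. It is a loop, because the $c$-th difference $\sum_ip_i(X-iw)$ vanishes. On the outward journey the path leaves column $j$ at height
\[
L_j=\sum_{0\le i\le j/w}p_i(j-iw),
\]
and it returns at height $0$. So \eqref{eq:loop} gives $u=\prod_{0\le j<cw}\Phi_{(j,L_j)}$. Note that $|L_j|\ll n$ and $L_w=n$.

For $1\le a\le n$ put
\[
u_a=T^{a-w}uT^{w-a}=\prod_{0\le j<cw}\Phi_{(a+j-w,\,L_j)}.
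\]
These elements commute. If we arrange a product of $j$ of them in order of increasing index and cancel adjacent powers of $T$, we get a loop of length $O(n+jw)$. This proves (1).

Separating the factor $j=w$, write
\[
u_a^\flat=\sum_{0\le l<n}b(\alpha_a+l\theta_a)+\rho_a.
\]
As $b$ is odd and non-zero, there are $\alpha^*\in\bb T$ and $0<\epsilon<1/4$ with $b(\alpha)\ge\epsilon$ whenever $\|\alpha-\alpha^*\|\le2\epsilon$. On the set
\[
\Omega_a=\{\xi:\|\alpha_a-\alpha^*\|\le\epsilon,\ \|\theta_a\|\le\epsilon/n\}
\]
we then have $u_a^\flat\ge\epsilon n-|\rho_a|$. The sets $\Omega_a$ have measure $4\epsilon^2/n$ and are pairwise independent, so their union has measure at least $4\epsilon^2-8\epsilon^4\ge2\epsilon^2$.

The term $\rho_a$ consists of $O(w)$ sums of the form \eqref{eq:rotation}, each of length $O(n)$ and with $\theta=\theta_{a'}$ for some $a'\ne a$. Conditionally on $\Omega_a$, each $r\theta_{a'}$ is still uniformly distributed. Since $\int_{\bb T}\min(n,\|\theta\|^{-1})\,d\theta\ll\log n$, we get $\int_{\Omega_a}|\rho_a|\ll n^{-1}w\log n$. Consequently
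\[
\int\max(0,u_1^\flat,\dots,u_n^\flat)\ge2\epsilon^3n-\sum_a\int_{\Omega_a}|\rho_a|\ge2\epsilon^3n-O(w\log n),
\]
which proves (2).
\end{proof}

\section{Dimensions over the function field}\label{sec:rank}

Put
\[
\kappa=\frac{c(c+1)}2+2c+1,\qquad\nu=g+g(c+1)+2\kappa=2c^2+10c+8.
\]
Thus $\kappa$ is the total weight of the coordinates of $[(a,l)]$, when $a$ has weight $1$ and $l$ has weight $c$. Our aim in this section is to show that $KW_n$ and $KW_n'$ have dimension $\asymp n^\nu$. Such dimensions may be computed over $\bar K$.

Let $D_s=\ker\pi_s\subseteq A$. For a divisor $D$ on $A$ write $\ca L(D)=H^0(A,\ca O(D))\subseteq K(A)$. For a $g$-tuple $\bs=(s_1,\dots,s_g)$ of points of $\bb Z^2$, put $D_\bs=\sum_iD_{s_i}$, and let $\det\bs$ be the determinant of $[s_1],\dots,[s_g]$ in a basis of $M$. The map $(\pi_{s_i})_i\colon A\to E^g$ has degree $(\det\bs)^2$, so
\[
D_{s_1}\cdots D_{s_g}=(\det\bs)^2.
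\]
Each $D_s$ is nef, and $D_\bs$ is ample if $\det\bs\ne0$. Recall from \cite[section 16]{Mumford} that an ample divisor $D$ on $A$ has no higher cohomology, and that $\dim\ca L(D)=D^g/g!$.

\begin{proposition}\label{prop:rankupper}
We have $\dim_KKW_n\ll n^\nu$.
\end{proposition}
\begin{proof}
Let $\Pi$ be the set of $(a,l)$ with $|a|\le Cn$ and $|l|\le Cn^c$, for a large constant $C$. Let $\tilde D_s=\pi_s^{-1}\{0,\pm P\}$, which is numerically equivalent to $3D_s$. By lemma \ref{lem:group}(1), the elements of $W_n'$ have poles only along the $\tilde D_s$ with $s\in\Pi$, of order $O(n)$. The same holds for loops of length $n$ by \eqref{eq:loop}, since each $\Phi_s$ is a product of factors $\phi_{s'}^{\pm1}$ with distinct $s'\in\Pi$. So lemma \ref{lem:reduction}(2) gives $W_n\subseteq\ca L(C'n\sum_{s\in\Pi}\tilde D_s)$. This space has dimension
\[
\ll n^g\sum_{\bs\in\Pi^g}(\det\bs)^2\ll n^g\cdot n^{g(c+1)}\cdot n^{2\kappa}.\qedhere
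\]
\end{proof}

For the lower bound we first produce functions with prescribed poles. The group $G$ acts on divisors, with $\gamma D_s=D_{\gamma s}$ and $\gamma\ca L(D)=\ca L(\gamma D)$.

\begin{lemma}\label{lem:fujita}
There is a positive multiple $H$ of $\sum_{s\in F_0}D_s$ such that, for every path $(\gamma_0,\dots,\gamma_n)$,
\[
\ca L(\gamma_0H)\cdots\ca L(\gamma_nH)=\ca L(\gamma_0H+\dots+\gamma_nH).
\]
\end{lemma}
\begin{proof}
Fujita's theorem \cite{Fujita}, valid in all characteristics, is as follows. Given a coherent sheaf $\ca F$ and an ample line bundle $L$ on a projective variety, there is a $j_0$ such that $H^i(\ca F\otimes L^j\otimes N)=0$ for all $i>0$, all $j\ge j_0$ and all nef $N$.

Let $H_0=\sum_{s\in F_0}D_s$, an ample divisor. We apply the theorem to the ideal of the diagonal in $A\times A$, with $L=\ca O(H_0)\boxtimes\ca O(\gamma H_0)$, for each of the finitely many $\gamma\in G_1$. We obtain a multiple $H$ of $H_0$ such that
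\[
\ca L(H)\otimes\ca L(\gamma H+N)\to\ca L(H+\gamma H+N)
\]
is surjective for all $\gamma\in G_1$ and all nef divisors $N$. Now take $\gamma=\gamma_i^{-1}\gamma_{i+1}$, translate by $\gamma_i$, and use descending induction on $i$.
\end{proof}

The space $\ca L(H)$ lies in the $K$-span of $R$, and does not depend on $V_0$. From now on we assume that $V_0$ was chosen so that $\ca L(H)\subseteq KV_0$.

\begin{corollary}\label{cor:poles}
If $\bs$ is a $g$-tuple of integer points of $[0,n]\times[0,n^c]$, then $\ca L(nD_\bs)\subseteq KW'_{Cn}$.
\end{corollary}
\begin{proof}
By lemma \ref{lem:group}(2), and because $1$ is a letter, there is a path of length $O(n)$ such that $\gamma_io$ equals each point of $\bs$ for at least $gn$ values of $i$. Since $\gamma_iH\ge D_{\gamma_io}$, we have $\sum_i\gamma_iH\ge nD_\bs$.
\end{proof}

To separate the contributions of different tuples, we need many points at which only $g$ of the divisors meet.

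\begin{lemma}\label{lem:simple}
For large $n$ there are disjoint sets $\Sigma_1,\dots,\Sigma_g$ of integer points of $[0,n]\times[0,n^c]$, with union $\Sigma$, such that
\begin{enumerate}
\item for every $\bs\in\prod_i\Sigma_i$ we have $\det\bs\ne0$, and the divisors $D_{s_i}$ meet transversally in a finite set $Z_\bs$;
\item there are $\gg n^{\nu-g}$ pairs $(\bs,Q)$ with $Q\in Z_\bs$ such that $Q$ lies on no $D_s$ with $s\in\Sigma\setminus\bs$.
\end{enumerate}
\end{lemma}
\begin{proof}
The functions $1,a,\dots,a^c,l,al$ are linearly independent. So we can choose closed rectangles $J_1,\dots,J_g\subseteq(0,1)^2$, with non-empty interiors and with disjoint projections to the first coordinate, such that the determinant of these functions does not vanish on $\prod J_i$. In characteristic $0$, let $\Sigma_i$ be the set of integer points $(a,l)$ with $(a/n,l/n^c)\in J_i$. In characteristic $p$, choose $s_1^0,\dots,s_g^0$ such that the $[s_i^0]$ form a basis of $M/pM$. The class of $[s]$ in $M/pM$ depends only on $s$ modulo some fixed integer, and we require in addition that the points of $\Sigma_i$ be congruent to $s_i^0$ modulo this integer.

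In either case $\Sigma_i$ is a product of two arithmetic progressions, of lengths $\asymp n$ and $\asymp n^c$. For $\bs\in\prod\Sigma_i$ the integer $\det\bs$ is invertible in $k$, and $|\det\bs|\asymp n^\kappa$. Thus $(\pi_{s_i})_i$ is an \'etale isogeny, which proves (1). Its kernel is $Z_\bs=\Hom(M/M_\bs,E(\bar K))$, where $M_\bs$ is spanned by the $[s_i]$. There are $\asymp n^{g(c+1)}$ tuples, and each has $\#Z_\bs\asymp n^{2\kappa}$. For (2) it is therefore enough to show that, on average over $\bs$, the proportion of $Z_\bs$ lying on some further $D_s$ tends to zero.

Let $s_0\in\Sigma\setminus\bs$, and write $s_i=(a_i,l_i)$. There is a primitive vector $\mu\in\bb Z^{g+1}$, unique up to sign, with
\[
\sum_{i=0}^g\mu_i[s_i]=0.
\]
The order of $[s_0]$ in $M/M_\bs$ is $|\mu_0|$, and Cramer's rule gives $|\mu|:=\max|\mu_i|\ll|\mu_0|$. The map $\pi_{s_0}$ sends $Z_\bs$ onto $E[\mu_0]$. So the proportion of $Z_\bs$ lying on $D_{s_0}$ is $\mu_0^{-2}\ll|\mu|^{-2}$.

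Now fix the columns $a_0,\dots,a_g$, and average over $l_0,\dots,l_g$, counting the cases $s_0\in\bs$ as zero. The vector $\mu$ satisfies the $c+1$ independent equations $\sum_i\mu_ia_i^j=0$, $0\le j\le c$. It thus lies in a fixed subspace of dimension $3$. This subspace projects injectively to some three coordinates, so contains $O(Y^3)$ integer vectors with $|\mu|\le Y$, for any $Y\ge1$. For a given $\mu$, the $l_i$ must satisfy
\[
\sum_i\mu_il_i=0,\qquad\sum_i\mu_ia_il_i=0.
\]
These equations are independent. Otherwise all the $s_i$ with $\mu_i\ne0$ would lie in one column; as $a_1,\dots,a_g$ are distinct and $\sum\mu_i=0$, this would force $s_0\in\bs$. So a given $\mu$ occurs for a proportion $O(n^{-2c})$ of the choices of $(l_i)$. The average of $|\mu|^{-2}$ is therefore
\[
\ll n^{-2c}\sum_{|\mu|\le Y}|\mu|^{-2}+Y^{-2}\ll n^{-2c}Y+Y^{-2},
\]
which is $O(n^{-4c/3})$ for $Y=n^{2c/3}$. Summing over the $O(n^{c+1})$ points $s_0$, the average proportion in question is $O(n^{1-c/3})$. This tends to zero since $c\ge4$.
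\end{proof}

\begin{proposition}\label{prop:ranklower}
We have $\dim_KKW_n'\gg n^\nu$.
\end{proposition}
\begin{proof}
We work over $\bar K$, in the notation of lemma \ref{lem:simple}. Let $(\bs,Q)$ be one of the pairs in (2). Local equations $v_1,\dots,v_g$ of the $D_{s_i}$ are coordinates at $Q$, and every $f\in\ca L(n\sum_{s\in\Sigma}D_s)$ has a Laurent expansion in them. We record the $(n-1)^g$ coefficients of $v_1^{-j_1}\cdots v_g^{-j_g}$ with $2\le j_i\le n$.

If $\bs'\ne\bs$ is another tuple in $\prod\Sigma_i$, then the functions in $\ca L(nD_{\bs'})$ have no pole along one of the $D_{s_i}$. So their coefficients recorded at $(\bs,Q)$ vanish.

On $\ca L(nD_\bs)$, taking these coefficients at all points of $Z_\bs$ amounts to restricting sections of $\ca O(nD_\bs)$ to the complete intersection $\bigcap_i(n-1)D_{s_i}$. The terms of the corresponding Koszul resolution are sums of the line bundles $\ca O(nD_\bs-(n-1)\sum_{i\in I}D_{s_i})$. These are ample, so have no higher cohomology, and the restriction map is surjective.

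Hence $\sum_\bs\ca L(nD_\bs)$ maps onto the space of all recorded coefficients, which has dimension $\gg(n-1)^gn^{\nu-g}$. By corollary \ref{cor:poles} we get $\dim_KKW'_{Cn}\gg n^\nu$. The spaces $W_n'$ increase with $n$, so the result follows.
\end{proof}

\section{Growth of the algebras}\label{sec:growth}

\begin{theorem}\label{thm:growth}
For every field $k$ and every integer $c\ge4$, the algebra $B_c$ is a finitely generated noetherian domain of growth $n^{d_c}$, where $d_c=(c+2)(5c+11)/2-1/c$.
\end{theorem}
\begin{proof}
By proposition \ref{prop:noetherian} only the growth remains to be computed. We have
\[
d_c=\Bigl(1+\frac{c(c+1)}2\Bigr)+\nu+\Bigl(2-\frac1c\Bigr).
\]
So by lemmas \ref{lem:group}(3) and \ref{lem:reduction}(1) it suffices to prove that $\dim_kW_n\asymp n^{\nu+2-1/c}$.

Lemma \ref{lem:integral}(2) and proposition \ref{prop:upper} give $h(W_n)\ll n^{2-1/c}$. The upper bound now follows from lemma \ref{lem:dimension}(1) and proposition \ref{prop:rankupper}.

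For the lower bound, let $n=w^c$ with $w$ large, and put $W=W'_{2n}$. This space contains $t^iW_n'$ for $0\le i\le n$, so $\dim_kW\gg n^{\nu+1}$ by proposition \ref{prop:ranklower}. By lemma \ref{lem:integral}(1) we have $h(W)\ll n$.

Let $u_1,\dots,u_n$ be as in proposition \ref{prop:lower}. By lemma \ref{lem:integral}(3) they have a linear combination $\psi$ with $h(\psi)\gg n$. Hence there is an integer $j$, independent of $n$, with $h(\psi^j)>h(W)$. By lemma \ref{lem:dimension}(2), the sum
\[
\sum_{0\le i\le w^{c-1}/j}\psi^{ij}W
\]
is direct. Each $\psi^{ij}$ occurring here is a linear combination of products of at most $w^{c-1}$ of the $u_a$, and so of loops of length $O(n)$. Since $W\subseteq W_{6n+1}$, the sum lies in $W_{Cn}$. Therefore
\[
\dim_kW_{Cn}\gg w^{c-1}n^{\nu+1}=n^{\nu+2-1/c}.
\]
The spaces $W_n$ increase, and consecutive $c$-th powers have bounded ratio, so the lower bound holds for all $n$.
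\end{proof}

\begin{corollary}\label{cor:main}
Let $k$ be a field, $c\ge4$ an integer, and $r\in\frac1c\bb Z$ with $r\ge6c^3$. Then there is a finitely generated noetherian domain over $k$ of growth $n^r$. There is also a connected graded domain of growth $n^r$, finitely generated in degree one.
\end{corollary}
\begin{proof}
The number $(c+2)(5c+11)/2$ is an integer, and is at most $6c^2$ for $c\ge4$. Choose $1\le j\le c$ with $r\equiv-j/c$ modulo $\bb Z$. Then $jd_c\le6c^3-1$, so $i=r-jd_c$ is a positive integer.

Growth functions multiply under tensor products, as one sees by taking the tensor product of generating spaces. So by proposition \ref{prop:noetherian} and theorem \ref{thm:growth},
\[
B'=B_c^{\otimes j}[X_1,\dots,X_{i-1}]
\]
is a finitely generated noetherian domain of growth $n^{r-1}$. The polynomial ring $B'[X]$ gives the first assertion. For the second, let $V'\ni1$ be a finite-dimensional generating space of $B'$, and take the subalgebra $\bigoplus_{n\ge0}(V')^nX^n$ of $B'[X]$.
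\end{proof}

\section{A worked example}\label{sec:example}

Take $c=4$. Then $A\cong E^7$, the group $G$ has class $4$ and Hirsch length $5$, and $\kappa=19$. The three contributions to the growth are $n^{11}$ from the group, $n^{80}$ from the dimension over $k(t)$, and $n^{7/4}$ from the height. Thus
\[
\GK B_4=11+80+\frac74=\frac{371}4.
\]
The loop \eqref{eq:spline} is
\[
\tau_{wX^3}\,T^w\,\tau_{-4wX^3}\,T^w\,\tau_{6wX^3}\,T^w\,\tau_{-4wX^3}\,T^w\,\tau_{wX^3}\,T^{-4w},
\]
of length $24w$. It equals the product of the $\phi_s$ over the lattice points under a cubic spline of width $4w$ and height $4w^4$. For $w=1$ the heights $L_0,\dots,L_3$ are $0,1,4,1$, and the loop is
\[
\phi_{(1,0)}\cdot\phi_{(2,0)}\phi_{(2,1)}\phi_{(2,2)}\phi_{(2,3)}\cdot\phi_{(3,0)}.
\]

Both the twist and the choice of ground field are needed. If we replace $T$ by $\sigma$, then every loop equals $1$ and $h(W_n)\ll n$, so the same estimates give $\GK(R\rtimes G)=11+80+1=92$. If instead we regard $K\otimes_SB_4$ as an algebra over $K$, then the height plays no part, and the dimension is $11+80=91$.

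\end{document}
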